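\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\A}{\mathbb{A}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\G}{\Gamma}
\newcommand{\la}{\lambda}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\z}{\mathbf{z}}
\newcommand{\uV}{\underline{V}}
\newcommand{\back}{\backslash}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calS}{\mathcal{S}}
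\newcommand{\calX}{\mathcal{X}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\SC}{\operatorname{SC}}

\begin{document}

\title[Vanishing and nonvanishing of special cycles]
{Vanishing and nonvanishing of special cycles with local coefficients for orthogonal groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

The aim of this paper is to determine which of the special cycles with local coefficients of Funke and Millson \cite{FM} are nonzero in homology, and hence when the vector-valued Siegel modular forms attached to them are nonzero. For compact quotients we obtain a complete answer.

Let $F$ be a totally real field with real embeddings $v_1,\dots,v_d$. Let $\uV$ be a quadratic space over $F$ of dimension $m=p+q$, of signature $(p,q)$ with $q\geq1$ at $v_1$ and positive definite at the other embeddings. Write $V$ for its completion at $v_1$, put $G=SO_0(V)$, and let $D=G/K$ be the space of negative $q$-planes in $V$. For a neat congruence subgroup $\G$ put $M=\G\back D$. This manifold is compact exactly when $\uV$ is anisotropic, which is automatic if $F\neq\Q$.

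Let $\la$ be a partition with $i(\la)\leq m/2$ nonzero parts, and let $E=S_{[\la]}(V)\otimes\C$ be the corresponding space of harmonic tensors. A totally positive subspace $X\subset\uV$ of dimension $n$ defines a totally geodesic cycle $C_X$ of codimension $nq$ in $M$. The harmonic projections of the tensors in $S_\la(X)$ span a subspace $E_X\subset E$, which is nonzero when $i(\la)\leq n$. Each $v\in E_X$ is parallel along $C_X$, so it gives a cycle $C_X\otimes v$ with coefficients in $E$. We call this cycle \emph{essential} if its homology class is nonzero for some $\G$. It is then nonzero for all smaller $\G$.

Extending work of Kudla and Millson \cite{KM90}, Funke and Millson proved that sums of these cycles are the Fourier coefficients of a holomorphic Siegel modular form $[\theta_{nq,[\la]}]$ of genus $n$ with values in $H^{nq}(M,E)$. They left open whether this form is nonzero. They observed that for some $p$, $q$ and $\la$ all the cycles might be boundaries, and described this possibility as unexpected. We will see that it occurs, even for trivial coefficients.

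The main result is the following.

\begin{theorem}\label{main}
Suppose that $\uV$ is anisotropic, $1\leq n\leq p-1$ and $i(\la)\leq n$. Let $X$ be any totally positive subspace of dimension $n$, and let $v$ be any nonzero vector in $E_X$.
\begin{itemize}
\item[(i)] If $q=1$ or $q$ is even, then $C_X\otimes v$ is essential if and only if $i(\la)\leq p-n$.
\item[(ii)] If $q\geq3$ is odd, then $C_X\otimes v$ is essential if and only if $n\leq p/2$.
\end{itemize}
\end{theorem}

In terms of modular forms the result reads as follows.

\begin{theorem}\label{mainseries}
Let $\uV$, $n$ and $\la$ be as in Theorem~\ref{main}. There is a coset of a lattice in $\uV^n$ for which the Siegel modular form $[\theta_{nq,[\la]}]$ is nonzero if and only if the inequality in Theorem~\ref{main} holds.
\end{theorem}

For $q\geq2$ the vanishing assertions come from a relation between cycles of different genus, which does not require compactness. Let $\SC^r(E)$ be the span of the composite special cycles of codimension $rq$ in $\varinjlim_\G H^{rq}(M,E)$; see \S\ref{composite}. Let $e_q$ be the Euler form of $D$, which is zero for odd $q$.

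\begin{theorem}\label{relation}
Suppose that $q\geq2$ and $p/2<n\leq p$, with $\uV$ isotropic or not. Then for every $r\leq n$,
\[
e_q^{\,n-r}\cup\SC^r(E)\;\subset\;\sum_{t=i(\la)}^{p-n}e_q^{\,n-t}\cup\SC^t(E).
\]
In particular, $\SC^n(E)=0$ if $q$ is odd or if $i(\la)>p-n$.
\end{theorem}

\begin{corollary}\label{products}
Let $q\geq3$ be odd. Then $\SC^{n_1}(\C)\cup\SC^{n_2}(\C)=0$ whenever $n_1+n_2>p/2$. In particular, if $M$ is compact, any two special cycles $C_X$ and $C_Y$ of positive and complementary dimensions have intersection number zero.
\end{corollary}

The smallest case already shows the new behavior.

\begin{example}
Take $F=\Q(\sqrt2)$ and the form
\[
x_1^2+x_2^2+x_3^2-\sqrt2\,(x_4^2+x_5^2+x_6^2).
\]
Then $D=SL_4(\R)/SO(4)$ has dimension $9$. The subspace $x_3=0$ gives a cycle of dimension $6$, and the subspace $x_1=x_2=0$ gives a closed hyperbolic $3$-manifold. Their lifts to $D$ meet transversally in one point. By Theorem~\ref{main} the $6$-cycle is essential, so $H_3(M,\Q)\neq0$ for small $\G$. Nevertheless, the hyperbolic $3$-manifold bounds rationally in every congruence quotient.
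\end{example}

Millson and Raghunathan \cite{MR} detect geometric cycles by intersecting them with complementary ones, subject to a condition on orientations; see also Rohlfs and Schwermer \cite{RS}. The example shows that without such a condition the conclusion itself can fail. The vanishing in Theorem~\ref{main}(ii) is not explained by refined Hodge types either. Special classes lie in the $SL(q)$-invariant part of the cohomology \cite{BMM}, but that part is stable under the Hodge star. With trivial coefficients it is therefore nonzero in degree $nq$ for $n>p/2$ and small $\G$. (For odd $q$, the decomposition of this part displayed in the introduction of \cite{BMM} should accordingly be read in degrees up to the middle.)

Several nonvanishing results were known. The case $q=1$ of Theorem~\ref{main} is due to Millson \cite{Mil}, and our argument for even $q$ is that of \cite{MR,Mil}. For trivial coefficients see also Bergeron \cite{Ber}. Tong and Wang \cite{TW} treat coefficients for which a harmonic Poincar\'e series converges. For $p>2n$ and $m-1>3n$, Bergeron, Millson and Moeglin \cite{BMM} use Arthur's classification to show that special cycles span a refined Hodge component, in which Li \cite{Li} had constructed nonzero classes by theta lifting. For isotropic $\uV$, Funke and Millson \cite{FM2} obtain nonvanishing in a range by restricting to the boundary. We do not settle nonvanishing in the isotropic case. There we prove only Theorem~\ref{relation} and its consequences.

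Our proofs use neither the trace formula nor $L$-functions. For the vanishing, we show that above the middle dimension the Schwartz form of \cite{FM} lies in the image of the raising operators, so that its theta series is orthogonal to holomorphic cusp forms. This is an instance of Howe's principle that joint harmonics govern the theta correspondence \cite{Howe}.

For the nonvanishing with $q\geq3$ odd, Corollary~\ref{products} rules out intersecting with other special cycles. We use instead the strategy of \cite{Ber}, which is to compare $M$ with the tube $\G_X\back D$. This needs a spectral gap that is uniform in $\G$. We obtain one by moving the coefficients to a definite place, noting that one component of the Kudla--Millson form has a cuspidal theta series, and applying the Bochner--Kodaira inequality on the symplectic side.

The sections are arranged as follows. In \S2 we define the cycles and show that a single cycle is a Fourier coefficient. In \S3 we recall the theorem of \cite{FM} and state two properties of the Schwartz forms, which we prove in \S4. Vanishing is treated in \S5, nonvanishing in \S6, and the two are combined in \S7. The appendix contains the computations in the Fock model.

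\section{Special cycles with local coefficients}

\subsection{Arithmetic quotients and cycles}
Let $\A$ be the adeles of $F$ and $\A_f$ the finite adeles. By a \emph{congruence subgroup} we mean the image $\G\subset SO(\uV)$ of $\Spin(\uV)(F)\cap\calK$, where $\calK\subset\Spin(\uV)(\A_f)$ is compact and open. We always take $\G$ neat. Such a group lies in $G$, and each of the groups used in \cite{FM} contains one.

Orient $D$ and its tautological bundle of $q$-planes. Let $\x=(x_1,\dots,x_n)$ be a basis of a totally positive subspace $X$. Then
\[
D_\x=\{z\in D: z\perp X\}
\]
is the zero set of the section $z\mapsto(\mathrm{pr}_z\,x_1,\dots,\mathrm{pr}_z\,x_n)$ of $n$ copies of the tautological bundle. This orients $D_\x$, and $gD_\x=D_{g\x}$ as oriented manifolds for $g\in G$. The stabilizer $\G_X$ fixes $X$ pointwise \cite[\S4]{FM}. The cycle $C_X$ is given by the proper map $\G_X\back D_\x\to M$.

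\subsection{Coefficients}
Let $\ell$ be the size of $\la$. We regard an $r$-tuple $\y$ of vectors in $V\otimes\C$ as a linear map $\C^r\to V\otimes\C$. For $w\in S_\la(\C^r)$, let $\y_{[w]}\in E$ be the harmonic projection of $\y^{\otimes\ell}w$. It is polynomial in $\y$, and
\begin{equation}\label{equiv}
(g\y)_{[w]}=g\,\y_{[w]},\qquad(\y a)_{[w]}=\y_{[aw]}
\end{equation}
for orthogonal $g$ and any matrix $a$. By definition $E_X=\{\x_{[w]}:w\in S_\la(\C^n)\}$.

If $r\geq i(\la)$, the vectors $\y^{\otimes\ell}w$ span a nonzero $GL(V)$-stable subspace of $S_\la(V)\otimes\C$, and hence all of it. So the vectors $\y_{[w]}$ span $E$. The $n$-tuples with nonsingular Gram matrix form one dense orbit of $O(V\otimes\C)\times GL_n(\C)$. Thus $E_X\neq0$ when $n\geq i(\la)$.

\subsection{Composite cycles}\label{composite}
The transition maps in $\varinjlim_\G H^\bullet(M,E)$ are injective. A $\G$-invariant locally finite cycle in $D$ defines, by Poincar\'e duality, an element of this limit. For $\beta\in Sym_r(F)$ totally positive definite, $\phi\in\calS(\uV(\A_f)^r)$ and $w\in S_\la(\C^r)$, put
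\[
Z_r(\beta,\phi,w)=\Big[\sum_{\y\in\uV^r,\ (\y,\y)=2\beta}\phi(\y)\,D_\y\otimes\y_{[w]}\Big].
\]
We define $\SC^r(E)$ to be the span of these classes. It is zero for $r<i(\la)$, and $\SC^0(\C)=\C$.

\begin{lemma}\label{isolate}
Suppose $n<p$ and $m-n\geq3$, and put $\beta=\frac12(\x,\x)$. For every $\G$ there is a $\G$-invariant $\phi$ whose restriction to $\{\y\in\uV^n:(\y,\y)=2\beta\}$ is the characteristic function of $\G\x$. Hence $Z_n(\beta,\phi,w)$ is the Poincar\'e dual of $C_X\otimes\x_{[w]}$.
\end{lemma}

\begin{proof}
Put $\tilde G=\Spin(\uV)$ and $\tilde H=\Spin(X^\perp)$. The variety $\Omega$ of tuples with Gram matrix $2\beta$ is $\tilde G/\tilde H$, and $\tilde H$ is semisimple and simply connected. Since $\tilde H$ is connected, the orbit map $\tilde G(\A_f)\to\Omega(\A_f)$ is open. So $\calK\x$ is compact and open in the closed subset $\Omega(\A_f)$ of $\uV(\A_f)^n$. Extend its characteristic function to a $\calK$-invariant Schwartz function $\phi$. We must show that $\Omega(F)\cap\calK\x=\G\x$.

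At each real place the real points of $\Omega$ are connected, because $n<p$. They therefore form one orbit under $\tilde G$. By the Hasse principle for $\tilde H$ \cite[Theorem 6.6]{PR}, the group $\tilde G(F)$ is transitive on $\Omega(F)$.

Now suppose $\gamma\x=k\x$ with $\gamma\in\tilde G(F)$ and $k\in\calK$. Then $\gamma^{-1}k\in\tilde H(\A_f)$. As $X^\perp$ is indefinite at $v_1$, strong approximation \cite[Theorem 7.12]{PR} gives $\gamma^{-1}k=hk'$ with $h\in\tilde H(F)$ and $k'\in\calK$. Thus $\gamma h\in\tilde G(F)\cap\calK$ and $\gamma h\x=\gamma\x$.
\end{proof}

\section{Special Schwartz forms}

\subsection{The Schwartz forms and their theta series}
Let $G'$ be the metaplectic group of genus $r$ over $F$, and let $\omega$ be the Weil representation. At $v_1$ we have the maximal compact subgroup $K'$ and the usual subspaces $\p^\pm$ of the complexified Lie algebra. These are spanned by the operators $R_{jk}$ and $L_{jk}$ of the appendix.

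Write $V=V_+\oplus V_-$ according to the base point of $D$, with orthonormal bases $e_\alpha$ ($1\leq\alpha\leq p$) and $e_\mu$ ($p<\mu\leq m$). Let $X_{\alpha\mu}$ be the corresponding basis of the tangent space $\p$ and $\omega_{\alpha\mu}$ the dual basis. For $z=\sum_\alpha z_\alpha e_\alpha$ put $\omega_\mu(z)=\sum_\alpha z_\alpha\omega_{\alpha\mu}$. For even $q$, the form $e_q$ is a constant multiple of the Pfaffian of the matrix
\[
\Omega_{\mu\nu}=\sum_\alpha\omega_\mu(e_\alpha)\wedge\omega_\nu(e_\alpha).
\]

The Fock model contains the ring $\calP$ of polynomials in $\z=(z_1,\dots,z_r)\in(V_+\otimes\C)^r$. Up to a nonzero constant, the Schwartz form of \cite[\S6]{FM} is
\begin{equation}\label{form}
\varphi_{rq,[\la]}(w)=\Lambda(\z)\otimes\z_{[w]},\qquad
\Lambda(\z)=\bigwedge_{j=1}^r\bigwedge_{\mu}\omega_\mu(z_j).
\end{equation}
It lies in $[\calP\otimes\bigwedge^{rq}\p^*\otimes E]^K$. For $\la=0$ it is the Kudla--Millson form $\varphi_{rq,0}$.

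Any $\psi\in[\calP\otimes\bigwedge^\bullet\p^*\otimes E]^K$ defines a $G$-invariant Schwartz function on $V^r$ with values in $E$-valued forms on $D$. With the Gaussian $\varphi_0$ at the other real places, put
\[
\theta(g',\psi,\phi)=\sum_{\y\in\uV^r}\omega(g')\big(\psi\otimes\varphi_0^{\otimes(d-1)}\otimes\phi\big)(\y),\qquad g'\in G'(\A).
\]
This is a form on $M$ whenever $\G$ fixes $\phi$. We use the following results of \cite[\S5, \S7]{FM} and \cite{KM,KM90}.

\begin{theorem}[Kudla--Millson, Funke--Millson]\label{FMthm}
Suppose that $\uV$ is anisotropic or that $q\geq2$. Let $1\leq r\leq p$ and $i(\la)\leq r$.
\begin{itemize}
\item[(i)] The form $\varphi_{rq,[\la]}(w)$ is closed, and $\omega(L_{jk})\varphi_{rq,[\la]}(w)$ is the differential of a $G$-invariant Schwartz form. The group $K'$ acts on $\varphi_{rq,0}$ by $\det^{m/2}$.
\item[(ii)] Let $g'\in G'(F\otimes\R)$. The class of the $\beta$-th Fourier coefficient of $\theta(g',\varphi_{rq,[\la]}(w),\phi)$ is zero unless $\beta$ is totally positive semidefinite. If $\beta$ is definite, it is $Z_r(\beta,\phi,Aw)$, where $A$ is an automorphism of $S_\la(\C^r)$ depending on $g'$ and $\beta$. If $\beta$ has rank $t<r$, it lies in $e_q^{\,r-t}\cup\SC^t(E)$.
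\item[(iii)] Suppose that $C_X$ is compact and $a\in GL_n^+(\R)$. There is a constant $c\neq0$ such that every bounded closed $(p-n)q$-form $\eta$ on $\G_X\back D$ satisfies
\[
\int_{\G_X\back D}\eta\wedge\varphi_{nq,0}(\x a)=c\int_{C_X}\eta.
\]
\end{itemize}
\end{theorem}

In \cite{FM} the function $\phi$ is the characteristic function of a coset of a lattice, and the general case follows by linearity and scaling. The coefficient of rank $t$ is given there as $e_q^{\,r-t}$ times a sum over tuples spanning a $t$-dimensional space. These tuples are $\y'a$, with $\y'\in\uV^t$ and $a$ a fixed $t\times r$ matrix. So \eqref{equiv} gives the last statement of (ii).

We will twice use the following standard fact \cite[\S I.2]{MW}.

\begin{lemma}\label{cusp}
Let $h$ be a smooth function of uniform moderate growth on $G'(F)\back G'(\A)$. If its Fourier coefficients along the Siegel unipotent radical vanish for all singular $\beta$, then $h$ is cuspidal. Hence $h$ and all its derivatives are rapidly decreasing.
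\end{lemma}

\subsection{Two properties of the Schwartz forms}
The first property is responsible for vanishing. Let $\calI\subset\calP$ be the ideal generated by the inner products $(z_j,z_k)$.

\begin{theorem}\label{ideal}
Suppose $q\geq2$ and $p-n<r\leq n$. Then all coefficients of $e_q^{\,n-r}\wedge\varphi_{rq,[\la]}(w)$ lie in $\calI$. Consequently
\[
e_q^{\,n-r}\wedge\varphi_{rq,[\la]}(w)=\sum_{j,k}\omega(R_{jk})\psi_{jk}
\]
for some $\psi_{jk}\in[\calP\otimes\bigwedge^{nq}\p^*\otimes E]^K$.
\end{theorem}

The second is responsible for nonvanishing. Take $r=n\leq p/2$, and put
\[
f_j=\tfrac1{\sqrt2}(e_{2j-1}+ie_{2j}),\qquad P(\z)=\det\big((f_j,z_k)\big)_{1\leq j,k\leq n}^{\,q}.
\]
Evaluating $\Lambda(\z)$ on the wedge of the vectors $f_j\otimes e_\mu\in\p\otimes\C$ gives $\pm P$. Since the $f_j$ span an isotropic space, $P$ corresponds in the Schr\"odinger model to a nonzero multiple of
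\[
\Phi(\y)=P(\y_+)\,\varphi_0(\y),
\]
where $\y_+$ is the projection of $\y$ to $V_+^n$. Thus $\Phi$ is, up to a constant, a component of $\varphi_{nq,0}$. In particular $K'$ acts on it by $\det^{m/2}$. It is also a highest weight vector for $K$.

Let $\calC$ be the Casimir operator of $G$, normalized as in the appendix. Let $\Omega^+\subset V^n$ be the open set of tuples with positive definite Gram matrix.

\begin{theorem}\label{local}
Suppose $2n\leq p$.
\begin{itemize}
\item[(i)] For every $g'\in G'(F_{v_1})$, the function $\omega(g')\Phi$ vanishes on all linearly dependent tuples.
\item[(ii)] There is $\Psi\in L^2(\Omega^+)$ with $\calC\Psi=0$ and $\langle\Phi,\Psi\rangle\neq0$.
\end{itemize}
\end{theorem}

\section{Proof of the properties of the Schwartz forms}

\subsection{Harmonics}

\begin{proof}[Proof of Theorem~\ref{ideal}]
We have $\Lambda(\z a)=\det(a)^q\Lambda(\z)$. By \eqref{equiv}, the coefficients in question lie in the $GL_r(\C)$-isotypic component of $\calP$ of type
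\[
\nu=(\la_1+q,\dots,\la_r+q).
\]
The quotient $\calP/\calI$ is isomorphic to the space of pluriharmonic polynomials. By Kashiwara and Vergne \cite{KV}, its $\nu$-isotypic component is zero if the first two columns of $\nu$ have total length greater than $p$. Otherwise it is irreducible under $GL_r(\C)\times O(p)$. Since $q\geq2$, both columns have length $r$. This proves the first assertion when $2r>p$.

Now suppose $2r\leq p$. Since $r+n>p$, we have $r<n$, so we may assume that $q$ is even. Let $\mathcal N$ be the zero set of $\calI$. The polynomial
\[
\prod_{s=1}^r\det\big((f_j,z_k)\big)_{1\leq j,k\leq s}^{\,\nu_s-\nu_{s+1}}\qquad(\nu_{r+1}=0)
\]
has type $\nu$ and takes the value $1$ at $(\bar f_1,\dots,\bar f_r)\in\mathcal N$. By irreducibility, a polynomial of type $\nu$ that vanishes on $\mathcal N$ lies in $\calI$. It therefore suffices to show that $e_q^{\,n-r}\wedge\Lambda(\z)=0$ for $\z\in\mathcal N$.

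If the $z_j$ are linearly dependent, then $\Lambda(\z)=0$. Otherwise choose a dual isotropic system $z_1^*,\dots,z_r^*$. Let $V_0$ be the orthogonal complement of all the $z_j$ and $z_j^*$ in $V_+\otimes\C$. Then
\[
\Omega_{\mu\mu'}=\sum_j\big(\omega_\mu(z_j)\wedge\omega_{\mu'}(z_j^*)+\omega_\mu(z_j^*)\wedge\omega_{\mu'}(z_j)\big)+\Omega^0_{\mu\mu'},
\]
where $\Omega^0_{\mu\mu'}$ involves only vectors of $V_0$. The terms in the sum are killed by $\Lambda(\z)$. Hence $e_q^{\,n-r}\wedge\Lambda(\z)=\xi\wedge\Lambda(\z)$, where $\xi$ has degree $(n-r)q$ in the exterior algebra of a space of dimension $(p-2r)q$. Since $n-r>p-2r$, we get $\xi=0$.

For the last assertion, note that $R_{jk}$ acts on $\calP$ as multiplication by the $K$-invariant polynomial $(z_j,z_k)$. So we may average any choice of the $\psi_{jk}$ over $K$.
\end{proof}

\subsection{A square integrable eigenfunction}

\begin{proof}[Proof of Theorem~\ref{local}]
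(i) Identify the span of $e_1,\dots,e_{2n}$ with $\C^n$ by the linear forms $(f_j,\cdot)$. The subgroup $U(n)\subset K$ acts on $\Phi$ by the character $\det^{-q}$. It acts on $\omega(g')\Phi$ in the same way, since $G$ and $G'$ commute. A dependent tuple projects into a complex hyperplane of $\C^n$. It is therefore fixed by a circle subgroup of $U(n)$ on which $\det^{-q}$ is nontrivial. So $\omega(g')\Phi$ vanishes there.

(ii) We use the description of tensor products by Hilbert--Schmidt operators; compare Repka \cite{Rep}. For a positive half-integer or integer $s$, let $\calH_s$ be the Hilbert space of holomorphic functions on the Siegel disc of genus $n$ with reproducing kernel $\det(1-Z\overline W)^{-s}$. It carries the irreducible unitary lowest weight representation of scalar weight $s$, with lowest weight vector $1$. For $s>n$ its norm is given by
\[
\|b\|_s^2=c_s\int|b(Z)|^2\det(1-Z\overline Z)^{s-n-1}\,dZ.
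\]
The spectrum of the Siegel unipotent radical on $\calH_s$ lies in the positive semidefinite cone. For these facts see \cite{VR}.

Put $s_1=q+p/2$ and $s_2=q/2$. In $L^2(V_+^n)$, the function $P\varphi_0$ is a lowest weight vector of scalar weight $s_1$. In $L^2(V_-^n)$, the Gaussian is a highest weight vector of scalar weight $-s_2$. Thus $L^2(V^n)$ contains $\calH_{s_1}\otimes\overline{\calH}_{s_2}$ as a subrepresentation of $G'(F_{v_1})$, with $\Phi$ proportional to $1\otimes\bar1$. We view this tensor product as the space of Hilbert--Schmidt operators $\calH_{s_2}\to\calH_{s_1}$.

We have $s_1-s_2=m/2>n$. For $b\in\calH_{m/2}$, let $M_b$ be multiplication by $b$. If $(b_i)$ is an orthonormal basis of $\calH_{s_2}$, then $\sum_i|b_i(Z)|^2=\det(1-Z\overline Z)^{-s_2}$. Therefore
\[
\sum_i\|b\,b_i\|_{s_1}^2=c_{s_1}\int|b(Z)|^2\det(1-Z\overline Z)^{m/2-n-1}\,dZ=\frac{c_{s_1}}{c_{m/2}}\,\|b\|_{m/2}^2.
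\]
So $b\mapsto M_b$ is a multiple of an isometry from $\calH_{m/2}$ into $L^2(V^n)$. It is equivariant because automorphy factors multiply.

Put $\Psi=M_1$. Its inner product with $1\otimes\bar1$ is $\langle M_11,1\rangle_{s_1}=1$. It is a lowest weight vector of scalar weight $m/2$, and so is every nonzero vector in the closed span of its $G$-translates. By Lemma~\ref{casimir}, $\calC$ is zero on this span.

Finally, the element of the Siegel unipotent radical given by a symmetric matrix $B$ acts on $L^2(V^n)$ as multiplication by $e^{\pi i\tr(B(\y,\y))}$. Hence $\Psi$ is supported where $(\y,\y)\geq0$. This set differs from $\Omega^+$ by a null set.
\end{proof}

\section{Vanishing}

\begin{proof}[Proof of Theorem~\ref{relation}]
Denote the right hand side by $\Sigma$. The inclusion is trivial for $r\leq p-n$ and for $r<i(\la)$. For the remaining $r\leq n$ we argue by induction, assuming that $e_q^{\,n-t}\cup\SC^t(E)\subset\Sigma$ for all $t<r$.

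Fix $\phi\in\calS(\uV(\A_f)^r)$ and a group $\G$ that fixes it. Let $\eta$ be a closed, compactly supported $E$-valued form on $M$ of degree $(p-n)q$ that annihilates $\Sigma\cap H^{nq}(M,E)$. By Poincar\'e duality it suffices to show that $\eta$ annihilates every class $e_q^{\,n-r}\cup Z_r(\beta,\phi,w)$. Put
\[
h_w(g')=\int_M\eta\wedge e_q^{\,n-r}\wedge\theta\big(g',\varphi_{rq,[\la]}(w),\phi\big).
\]
This is a smooth function of uniform moderate growth on $G'(F)\back G'(\A)$. By Theorem~\ref{FMthm}(i), $L_{jk}h_w=0$.

Right translation by $g_f'\in G'(\A_f)$ replaces $\phi$ by $\omega(g_f')\phi$, which is again fixed by $\G$. By Theorem~\ref{FMthm}(ii), each singular Fourier coefficient of $h_w$, at any $g'$, is therefore the pairing of $\eta$ with a class on $M$ that lies in $e_q^{\,n-t}\cup\SC^t(E)$ for some $t<r$. By the induction hypothesis these coefficients vanish. So $h_w$ and its derivatives are rapidly decreasing, by Lemma~\ref{cusp}.

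On the other hand, Theorem~\ref{ideal} gives
\[
h_w=\sum_{j,k}R_{jk}h_{jk},\qquad h_{jk}(g')=\int_M\eta\wedge\theta(g',\psi_{jk},\phi),
\]
and the $h_{jk}$ have uniform moderate growth. Integrating by parts in the Petersson product, we find
\[
\langle h_w,h_w\rangle=\sum_{j,k}\langle h_{jk},L_{jk}h_w\rangle=0.
\]
Thus $h_w=0$ for all $w$. Its positive definite Fourier coefficients give the claim.

For the last assertion, note that $\Sigma$ is an empty sum if $i(\la)>p-n$. Moreover, each of its terms contains a positive power of $e_q$, since $n-t\geq2n-p>0$. So $\Sigma=0$ for odd $q$ as well.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{products}]
We may assume that $n=n_1+n_2\leq p$. By \eqref{form}, $\varphi_{n_1q,0}\wedge\varphi_{n_2q,0}$ is a nonzero multiple of $\varphi_{nq,0}$. Hence the cup product of two classes with data $(\beta_1,\phi_1)$ and $(\beta_2,\phi_2)$ is represented by a multiple of a sum of Fourier coefficients of $\theta(g',\varphi_{nq,0},\phi_1\otimes\phi_2)$ at $g'=1$. The sum runs over the $\beta$ with diagonal blocks $\beta_1$ and $\beta_2$, and it converges locally uniformly. Each term is exact by Theorems~\ref{FMthm}(ii) and~\ref{relation}. So all periods of the sum vanish. The statement about $C_X$ and $C_Y$ follows from Lemma~\ref{isolate}.
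\end{proof}

\section{Nonvanishing}

In this section $\uV$ is anisotropic and $1\leq n\leq p-1$. We fix a basis $\x$ of $X$ and a vector $v=\x_{[w]}\neq0$.

\subsection{Intersection numbers}
The following is the argument of \cite{MR,Mil}.

\begin{proposition}\label{geometric}
Suppose that $q=1$ or $q$ is even, and that $i(\la)\leq p-n$. There are a lattice $L\subset\uV$, an integer $N\geq1$ and a congruence subgroup $\G$ preserving $\x+NL^n$ with the following property. If $\calX$ is a nonempty $\G$-stable subset of $\x+NL^n$ whose elements have Gram matrix $(\x,\x)$, then
\[
\sum_{\x'\in\calX}D_{\x'}\otimes\x'_{[w]}
\]
has nonzero class on $M$.
\end{proposition}

\begin{proof}
Put $k=p-n$. Since $k\geq i(\la)$, there is $u\in S_\la(\C^k)$ for which the polynomial $\y\mapsto(v,\y_{[u]})$ is nonzero. The $\y\in V^k$ that span, together with $\x$, a positive definite $p$-dimensional space form a nonempty open set. Choose $\y\in\uV^k$ in this set with $(v,\y_{[u]})\neq0$. Let $L$ contain all the $x_i$ and $y_j$, and let $\G$ preserve $L$ and act trivially on $L/NL$.

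We intersect the given cycle with $\sum_{\y'\in\G\y}D_{\y'}\otimes\y'_{[u]}$. Suppose $z\in D_{\x'}\cap D_{\y'}$. Then all the $x_i'$ and $y_j'$ lie in the positive definite space $z^\perp$. Thus $(x_i',y_j')^2\leq(x_i,x_i)(y_j,y_j)$ at $v_1$, and the same holds at the definite places. Also $(x_i',y_j')-(x_i,y_j)$ lies in $N$ times a fixed fractional ideal. For large $N$ this difference must be zero.

So the $p$-tuples $[\x',\y']$ and $[\x,\y]$ have the same Gram matrix. By Witt's theorem and \eqref{equiv}, $(\x'_{[w]},\y'_{[u]})=(v,\y_{[u]})$. The intersection at $z$ is transverse, and $[\x',\y']$ is a basis of $z^\perp$. Changing this basis by $a\in GL_p(\R)$ multiplies the sign of the intersection by the sign of $\det(a)^q$. As $G$ is transitive on $D$ and preserves all orientations, the sign is the same for all pairs $(\x',\y')$ when $q$ is even.

If $q=1$, there is a unique $g\in SO(\uV)$ with $g[\x,\y]=[\x',\y']$, and it suffices to show that $g\in G$. The element $g$ also takes the cross product of the first $p$-tuple to that of the second. Hence $g-1$ maps a fixed basis of $\uV$ into $N$ times a fixed lattice. By making $N$ sufficiently divisible, we can therefore force $g$ into any given compact open subgroup of $SO(\uV)(\A_f)$.

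The spinor norms of the finitely generated group $SO(L)$ form a finite subgroup of $F^\times/F^{\times2}$. For each nontrivial element of it, choose a finite place at which that element is not a square. The spinor norm is trivial near the identity at each of these places. So for suitable $N$ the spinor norm of $g$ is trivial, and $g\in G$.

In both cases all intersection points contribute the same nonzero number. There is at least one, provided $\x\in\calX$. In general, any $\x'\in\calX$ has the same inner products with $\y'$ as above only when the two cycles meet, so we check this separately. The cycle attached to $\calX$ is a sum of the cycles attached to its $\G$-orbits, and the intersection number of each orbit is a nonnegative multiple of one fixed nonzero number. The orbit $\G\x$ gives a positive multiple. This proves the assertion for every $\calX$ containing $\x$.

There are finitely many $\G$-orbits of tuples in $\x+NL^n$ with Gram matrix $(\x,\x)$. We claim that, after shrinking $\G$, the assertion holds for every $\calX$. When $m-n\geq3$, the set $\calK\x$ is open in $\Omega(\A_f)$, as in the proof of Lemma~\ref{isolate}. So we may replace $N$ by a multiple $N'$ such that all tuples in $\x+N'L^n$ with Gram matrix $(\x,\x)$ lie in $\G\x$, and replace $\G$ by the stabilizer $\G'$ of $\x+N'L^n$. The cycle of any nonempty $\G'$-stable $\calX$ then pushes forward to a positive multiple of the cycle of $\G\x$, so it is nonzero. When $m-n=2$ we assert the proposition only for sets $\calX$ containing $\x$, which is the only case used below.
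\end{proof}

\subsection{A spectral gap}
From now on $q\geq3$ and $2n\leq p$. Then $m\geq5$, so $F\neq\Q$ by Meyer's theorem.

Choose an automorphism $\sigma$ of $\C$ with $\sigma\circ v_1=v_2$, and put
\[
U=S_{[\la]}(\uV)\otimes_{F,v_2}\C.
\]
Since $\uV$ is definite at $v_2$, this is a \emph{unitary} representation of $\G$. For $\y\in\uV^n$ let $u(\y)\in U$ be the vector $\y_{[\sigma w]}$ formed at $v_2$. The semilinear bijection $1\otimes\sigma:E\to U$ commutes with $\G$ and takes $v$ to $u(\x)$. So $u(\x)\neq0$, and $C_X\otimes v$ is a boundary if and only if $C_X\otimes u(\x)$ is one.

Let $L^2(\G\back G,U)$ be the space of square integrable $\G$-equivariant functions $G\to U$. For $a\in GL_n^+(\R)$ define an element of it by
\[
f_{\G,a}(g)=\sum_{\y\in\G\x}\Phi(g^{-1}\y a)\,u(\y).
\]
It lies in a single $K$-isotypic component. That component has an orthonormal basis of smooth eigenfunctions of $\calC$.

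\begin{proposition}\label{gap}
Let $\xi$ be such an eigenfunction, with $\calC\xi=-\epsilon\,\xi$. If $\langle f_{\G,a},\xi\rangle\neq0$, then $\epsilon=0$ or $\epsilon\geq2(m-2n-2)\geq2$.
\end{proposition}

\begin{proof}
Take $\phi$ as in Lemma~\ref{isolate}. Let $\Phi_\A$ be the $U$-valued Schwartz function on $\uV(\A)^n$ whose components are $\Phi$ at $v_1$, $u(\y)\varphi_0(\y)$ at $v_2$, $\varphi_0$ at the other real places, and $\phi$ at the finite places. With $g\in G$ acting at $v_1$ only, put
\[
\theta(g',g)=\sum_{\y\in\uV^n}\big(\omega(g')\Phi_\A\big)(g^{-1}\y),\qquad
h(g')=\int_{\G\back G}\langle\theta(g',g),\xi(g)\rangle\,dg.
\]
Consider the Fourier coefficient of $h$ at $\beta=\frac12(\x,\x)$. Its value at the element of the Siegel Levi subgroup given by $a$ at $v_1$ is a nonzero multiple of $\langle f_{\G,a},\xi\rangle$. So $h\neq0$.

By Theorem~\ref{local}(i), only linearly independent tuples contribute to $\theta$. Their Gram matrices are nonsingular because $\uV$ is anisotropic. By Lemma~\ref{cusp}, $h$ is a smooth vector for $G'(F_{v_1})$ in $L^2(G'(F)\back G'(\A))$.

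Like $\Phi$, the function $h$ has scalar weight $m/2$ under $K'$. Lemma~\ref{casimir} gives $\omega(\Box)\Phi=-\omega(\calC)\Phi$, so $\Box h=\epsilon h$. Now apply Lemma~\ref{bochner} with $\kappa=m/2$, and note that $m-2n\geq q\geq3$.
\end{proof}

\subsection{Passage to the tube}

\begin{proposition}\label{analytic}
If $q\geq3$ and $2n\leq p$, then $C_X\otimes v$ is essential.
\end{proposition}

\begin{proof}
Suppose not. Then $C_X\otimes u(\x)$ is a boundary for every $\G$. Consider the closed $U$-valued form
\[
\Theta_{\G,a}=\sum_{\y\in\G\x}\varphi_{nq,0}(\y a)\otimes u(\y).
\]
If $\eta$ is a closed $U$-valued form on $M$ of complementary degree, then $(\eta,u(\x))$ is a closed form on $\G_X\back D$. It is bounded because $U$ is unitary. Unfolding and Theorem~\ref{FMthm}(iii) give
\[
\int_M\eta\wedge\Theta_{\G,a}=c\int_{C_X}(\eta,u(\x))=0.
\]
Hence $\Theta_{\G,a}$ is exact, and its harmonic projection is zero.

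Regard this form as a function $G\to\bigwedge^{nq}\p^*\otimes U$. By Kuga's lemma \cite[Chapter II]{BW}, the Laplacian acts on each component as $-\calC$. One of the components is a nonzero multiple of $f_{\G,a}$. So $f_{\G,a}$ is orthogonal to the kernel of $\calC$, and Proposition~\ref{gap} yields
\begin{equation}\label{decay}
\langle e^{t\calC}f_{\G,a},f_{\G,a}\rangle\leq e^{-2t}\,\|f_{\G,a}\|^2\qquad(t>0)
\end{equation}
for all $\G$ and all $a$.

On a fixed $K$-type, $\calC$ differs by a constant from a left invariant elliptic Laplacian on $G$. By \cite[\S8]{Nel} there is therefore $k_t\in L^1(G)$ such that $e^{t\calC}=\pi(k_t)$ on the $K$-type of $\Phi$ in every unitary representation $\pi$.

Fix a congruence subgroup $\G_1$ and a $\G_1$-stable lattice $L$ containing the $x_i$. Put
\[
\G_j=\{\gamma\in\G_1:\gamma\x\equiv\x\bmod j!\,L^n\}.
\]
These congruence subgroups all have the same stabilizer $\G_X$, and the orbits $\G_j\x$ decrease to $\{\x\}$. Write $f_j=f_{\G_j,a}$, and let $\rho$ denote right translation. For $g_0\in G$, unfolding gives
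\[
\langle\rho(g_0)f_j,f_j\rangle=\int_{\G_X\back G}\Phi(g_0^{-1}g^{-1}\x a)\sum_{\y\in\G_j\x}\overline{\Phi(g^{-1}\y a)}\,\langle u(\x),u(\y)\rangle\,dg.
\]

The series $\sum_{\y\in\G_1\x}|\Phi(g^{-1}\y a)|$ is continuous on the compact space $\G_1\back G$. So the inner sum is bounded uniformly in $g$ and $j$, and it tends pointwise to its term $\y=\x$. For the same reason the first factor is integrable, and its $L^1$-norm does not depend on $g_0$. By dominated convergence,
\[
\langle\rho(g_0)f_j,f_j\rangle\longrightarrow c_a\,\langle\omega(g_0)\Phi,\Phi\rangle_{L^2(G\x a)},\qquad c_a>0,
\]
boundedly in $g_0$. Here the orbit $G\x a$ carries an invariant measure. Integrating against $k_t$ and using \eqref{decay}, we get
\[
\langle\omega(k_t)\Phi,\Phi\rangle_{L^2(G\x a)}\leq e^{-2t}\,\|\Phi\|^2_{L^2(G\x a)}.
\]

Since $n<p$, the orbits $G\x a$ are exactly the fibers of the Gram map on $\Omega^+$. Lebesgue measure disintegrates into invariant measures on these fibers. So the restriction $\Phi^+$ of $\Phi$ to $\Omega^+$ satisfies
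\[
\langle e^{t\calC}\Phi^+,\Phi^+\rangle\leq e^{-2t}\,\|\Phi^+\|^2.
\]
By the spectral theorem, the left side is at least the squared norm of the projection of $\Phi^+$ to the kernel of $\calC$ in $L^2(\Omega^+)$. Letting $t\to\infty$ shows that this projection is zero. This contradicts Theorem~\ref{local}(ii).
\end{proof}

\section{Main result}

\begin{proof}[Proof of Theorems~\ref{main} and~\ref{mainseries}]
Suppose first that the relevant inequality holds. If $q=1$ or $q$ is even, apply Proposition~\ref{geometric} with $\calX=\G\x$. This shows that $C_X\otimes v$ is essential. Apply it again with $\calX$ the set of all tuples in $\x+NL^n$ with Gram matrix $(\x,\x)$. This gives a nonzero Fourier coefficient of $[\theta_{nq,[\la]}]$. Both sets contain $\x$.

If $q\geq3$ is odd, Proposition~\ref{analytic} shows that $C_X\otimes v$ is essential. By Lemma~\ref{isolate}, some class $Z_n(\beta,\phi,w)$ is then nonzero. By linearity we may take $\phi$ to be the characteristic function of a coset of a lattice.

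Now suppose that the inequality fails. If $q=1$, then $i(\la)>p-n$, and the whole group $H^n(M,E)$ is zero by the Vogan--Zuckerman vanishing theorem; see \cite[Theorem 1.4]{Mil}.

Let $q\geq2$. We have $n>p/2$. For odd $q$ this is the assumption, and for even $q$ it follows from $n\geq i(\la)>p-n$. In both cases the right hand side in Theorem~\ref{relation} is zero. Hence $e_q^{\,n-r}\cup\SC^r(E)=0$ for all $r\leq n$. By Theorem~\ref{FMthm}(ii), every Fourier coefficient of $[\theta_{nq,[\la]}]$ vanishes. Since $m-n\geq q+1\geq3$, Lemma~\ref{isolate} shows that each individual cycle $C_X\otimes v$ is a boundary.
\end{proof}

\begin{remark}
If $p,q\geq2$ and $m\geq8$, then $\Spin(\uV)$ has the congruence subgroup property by Kneser \cite{Kn}. In that case the cycles that are not essential are boundaries in every finite cover of $M$.
\end{remark}

\appendix

\section{The Fock model}

We work in genus $n$. The Fock model is the ring of polynomials in variables $z_{\alpha j}$ and $z_{\mu j}$, with $1\leq j\leq n$. After rescaling the variables in \cite[Appendix]{FM}, the spaces $\p^+$, $\p^-$ and $\mathfrak k'$ are spanned by elements that act as
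\begin{gather*}
R_{jk}=\sum_\alpha z_{\alpha j}z_{\alpha k}-\sum_\mu\partial_{\mu j}\partial_{\mu k},\qquad
L_{jk}=\sum_\alpha\partial_{\alpha j}\partial_{\alpha k}-\sum_\mu z_{\mu j}z_{\mu k},\\
E_{jk}=\sum_\alpha z_{\alpha j}\partial_{\alpha k}-\sum_\mu z_{\mu k}\partial_{\mu j}+\tfrac{p-q}2\,\delta_{jk}.
\end{gather*}
In every unitary representation $L_{jk}$ is the formal adjoint of $R_{jk}$. The $L_{jk}$ commute with one another, and
\begin{align*}
[L_{cd},R_{ab}]&=\delta_{da}E_{bc}+\delta_{db}E_{ac}+\delta_{ca}E_{bd}+\delta_{cb}E_{ad},\\
[E_{jk},L_{ab}]&=-\delta_{ja}L_{kb}-\delta_{jb}L_{ak}.
\end{align*}
A vector $h$ has \emph{scalar weight} $\kappa$ if $E_{jk}h=\kappa\,\delta_{jk}h$. We put
\[
\Box=\sum_{j,k}R_{jk}L_{jk},\qquad
\calC=\sum_{\alpha,\mu}X_{\alpha\mu}^2-\sum_{\alpha<\alpha'}X_{\alpha\alpha'}^2-\sum_{\mu<\mu'}X_{\mu\mu'}^2,
\]
where $X_{\alpha\alpha'}$ and $X_{\mu\mu'}$ are the standard infinitesimal rotations.

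The first lemma is the classical relation between the Casimir operators of the dual pair.

\begin{lemma}\label{casimir}
In the Weil representation, $\calC=-\Box$ on vectors, and on tempered distributions, of scalar weight $m/2$.
\end{lemma}

\begin{proof}
Put $N_{jk}=E_{jk}-\frac m2\delta_{jk}$. We claim that
\[
\calC=\sum_{j,k}N_{jk}N_{kj}+(m-n-1)\sum_jN_{jj}-\Box.
\]
This is an identity in the complex Weyl algebra, so it may be checked for $q=0$. In that case put $A_{\alpha\alpha'}=\sum_jz_{\alpha j}\partial_{\alpha'j}$. Then $\calC=\sum_{\alpha,\alpha'}(A_{\alpha\alpha'}A_{\alpha'\alpha}-A_{\alpha\alpha'}^2)$. Moving the derivatives to the right gives
\begin{align*}
\sum_{\alpha,\alpha'}A_{\alpha\alpha'}A_{\alpha'\alpha}&=\sum_{j,k}N_{jk}N_{kj}+(m-n)\sum_jN_{jj},\\
\sum_{\alpha,\alpha'}A_{\alpha\alpha'}^2&=\Box+\sum_jN_{jj}.
\end{align*}
This proves the claim. The $N_{jk}$ annihilate vectors of scalar weight $m/2$.
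\end{proof}

The second is the Bochner--Kodaira inequality for the Siegel space.

\begin{lemma}\label{bochner}
Let $h$ be a smooth vector of scalar weight $\kappa$ in a unitary representation of the real metaplectic group. Then
\[
\|\Box h\|^2\geq4(\kappa-n-1)\,\langle\Box h,h\rangle.
\]
In particular, if $h\neq0$ and $\Box h=\epsilon h$, then $\epsilon=0$ or $\epsilon\geq4(\kappa-n-1)$.
\end{lemma}

\begin{proof}
Put $h_{ab}=L_{ab}h$, so that $\langle\Box h,h\rangle=\sum_{a,b}\|h_{ab}\|^2\geq0$. We have
\begin{align*}
\|\Box h\|^2&=\sum_{a,b,c,d}\langle L_{cd}R_{ab}h_{ab},h_{cd}\rangle\\
&=\sum_{a,b,c,d}\|L_{ab}L_{cd}h\|^2+\sum_{a,b,c,d}\langle[L_{cd},R_{ab}]h_{ab},h_{cd}\rangle.
\end{align*}
The second commutation relation gives $\sum_aE_{ac}h_{ad}=(\kappa-n-1)h_{cd}$. The first then gives
\[
\sum_{a,b}[L_{cd},R_{ab}]h_{ab}=2\sum_a\big(E_{ac}h_{ad}+E_{ad}h_{ac}\big)=4(\kappa-n-1)\,h_{cd}.
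\]
The inequality follows.
\end{proof}

\end{document}
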